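# The density of states of percolation has a continuous part whenever there is an infinite cluster

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the expected spectral measure of supercritical bond or site percolation on $\mathbb Z^d$ has a continuous part in every dimension. This answers a question of Bordenave, Sen and Virág. More generally, on every unimodular transitive graph and for $p<1$, the mass of the continuous part is comparable to the percolation probability $\theta(p)$, uniformly down to the critical point. As consequences, we determine when the switch–walk–switch simple random walk on a lamplighter group has pure point spectrum, and we show that incipient infinite clusters have a continuous part.

## 1. Introduction

Let $(G,o)$ be a unimodular random rooted simple graph with vertex set $V$, for example a Cayley graph. Perform Bernoulli bond or site percolation with parameter $p$. Let $A$ be the adjacency operator of the open subgraph on $\ell^2(V)$, with closed sites treated as isolated vertices. The *expected spectral measure*, or *density of states*, is the probability measure $\mu$ defined by
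$$\int\frac{d\mu(\lambda)}{z-\lambda}=\mathbb E\langle e_o,(z-A)^{-1}e_o\rangle .$$
It is the limiting eigenvalue distribution of any sequence of bounded-degree finite graphs converging locally to the cluster of $o$ [BL]. Put
$$\operatorname{cont}(\mu)=1-\sum_\lambda\mu(\{\lambda\}),\qquad \theta=\mathbb P(\text{the cluster of }o\text{ is infinite}).$$
The eigenvalues of finite graphs form a countable set, so $\operatorname{cont}(\mu)\le\theta$. On $\mathbb Z^d$ the infinite cluster also contributes a dense set of atoms [CCFST, V]. The problem is whether the atoms carry all the mass.

### Previous results

Bordenave, Sen and Virág [BSV] proved that $\operatorname{cont}(\mu)>0$ for supercritical bond percolation on $\mathbb Z^2$, by an argument that uses planarity. They also proved it for unimodular trees with at least two ends. They asked:

> Does supercritical bond percolation on $\mathbb Z^d$ have a continuous part in its expected spectral measure for every $d\ge2$?

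See [B1] for a recent survey. Continuity of $\mu$ is known for anisotropic models in which *all* edges in one direction are kept, on $\mathbb Z^d$ [BSV] and on suitable Cayley graphs of indicable groups [B2]. To my knowledge the question was open for every $d\ge3$.

Lehner, Neuhauser and Woess [LNW], extending [GZ], proved that lamplighter walks have pure point spectrum when an associated site percolation has only finite clusters. Lehner [L] records the conjecture that continuous spectrum occurs in at least some supercritical cases. The results of [BSV] confirm this when the base graph is a tree.

### New results

**Theorem 1.** *Let $(G,o)$ be unimodular with all degrees in $[3,\Delta]$. Consider bond or site percolation with $p\in[\varepsilon,1-\varepsilon]$, where $\varepsilon>0$. Then*
$$\operatorname{cont}(\mu)>0\iff\theta>0 .$$
*If $G$ is a fixed unimodular transitive graph, then*
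$$c\,\theta\le\operatorname{cont}(\mu)\le\theta,$$
*where $c>0$ depends only on $\Delta$ and $\varepsilon$.*

The case $G=\mathbb Z^d$ answers the question of [BSV], since $\mu$ is absolutely continuous there at $p=1$. For general Cayley graphs the restriction $p<1$ is necessary, because a Cayley graph can have pure point spectrum [GZ].

**Corollary 2.** *Let $G$ be a Cayley graph of a finitely generated group $\Gamma$, and let $F$ be a nontrivial finite group. Consider the switch–walk–switch walk on $F\wr\Gamma$, with uniform switches and simple random walk steps on $G$. It has pure point spectrum if and only if site percolation on $G$ with $p=1/|F|$ has no infinite cluster.*

For example, the walk on $(\mathbb Z/2)\wr\mathbb Z^3$ has a continuous spectral component, since $p_c^{\rm site}(\mathbb Z^3)<1/2$ [CR].

**Corollary 3.** *Let $d\ge2$. Take any local weak limit, along a sequence $p_n\downarrow p_c$, of the cluster of $0$ in $\mathbb Z^d$ conditioned to be infinite. Its expected spectral measure has a continuous part of mass at least $c(d)>0$.*

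Theorem 1 concerns the averaged measure and does not assert delocalization. On regular trees just above $p_c$, the operator $A$ almost surely has no absolutely continuous spectrum [BO].

### Method

Following Bordenave and Lelarge [BL], we work with the resolvent of the infinite rooted graph and eliminate pendant subgraphs by a Schur complement. They use this to obtain a recursion on trees. We use it on an arbitrary graph, where it turns a rare pendant "comb" into a random, energy-dependent potential that takes many values.

If $\mu$ were purely atomic, a very sparse set of vertices would see very little of the spectrum. We show that a set of comb roots can be moved and merged into ever sparser sets while losing only a summable fraction of the spectrum it sees.

The use of von Neumann dimension, and of shortest paths to prevent cancellation, follows [BSV]. The zero count in Proposition 5 is modelled on the bound for the number of transmission zeros in linear control theory. Lemma 8 adapts the landmark sampling of Thorup and Zwick [TZ].

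## 2. Preliminaries

Assume $\theta>0$. Constants $C$, and the meaning of "$\ell$ large", depend only on $\Delta,\varepsilon$ when $G$ is a fixed transitive graph. Otherwise they may also depend on $\theta$. We will bound
$$\gamma=\operatorname{cont}(\mu)/\theta$$
from below by a positive constant of this kind, which proves Theorem 1.

Let $I$ be the union of the infinite clusters. We write $d$ and $B(v,r)$ for distances and balls in the **open** subgraph, and $B_G(v,r)$ for balls in $G$. Give the vertices i.i.d. uniform labels $\xi(v)$. Further random choices use fresh independent labels. Except for the exploration in Lemma 6, all constructions are measurable and equivariant.

For $Y\subset V$, let $\pi_Y(v)$ be the point of $Y$ nearest to $v$ in the distance $d$, with ties broken by the smallest label. It is defined when the cluster of $v$ meets $Y$.

**Density.** Put $\rho(W)=\theta^{-1}\mathbb P(o\in W)$, so that $\rho(I)=1$. We use the mass transport principle [AL] freely. In particular:

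- If the nonempty fibres of a map $\phi$ on $W$ have sizes in $[a,b]$, then $a\rho(\phi W)\le\rho(W)\le b\rho(\phi W)$.
- An equivariant set meets each infinite cluster in zero or infinitely many points.

**Dimension.** For an equivariant closed subspace $U\subset\ell^2(V)$ with orthogonal projection $P_U$, put $\dim U=\theta^{-1}\mathbb E\langle e_o,P_Ue_o\rangle$. By unimodularity this comes from a finite normal trace [AL, §5; BSV, §2]. It therefore has the following standard properties.

**(D1)** It is monotone, it is continuous along increasing unions, and
$$\dim\overline{U+U'}+\dim(U\cap U')=\dim U+\dim U'.$$

**(D2)** If $T:U_1\oplus\dots\oplus U_k\to\ell^2(V)$ is bounded and equivariant, then $\dim\overline{\operatorname{ran}T}\le\sum_i\dim U_i$. Equality holds if $T$ is injective.

**The spectrum seen from a set.** Let $\mathcal A$ be the countable set of atoms of $\mu$. Let $P_\lambda$ be the projection onto $\ker(\lambda-A)$. Define
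$$H_\lambda(W)=\overline{P_\lambda\ell^2(W)},\qquad K(W)=\gamma+\sum_{\lambda\in\mathcal A}\dim H_\lambda(W).$$
By (D1), $K$ is monotone and continuous along increasing unions. It is also submodular: $K(W\cup X)-K(W)$ is nonincreasing in $W$.

Let $H(W)$ be the smallest closed $A$-invariant subspace containing $\ell^2(W)$. It is contained in $\bigoplus_{\lambda\in\mathcal A} H_\lambda(W)\oplus\operatorname{ran}\mathbf 1_{\mathbb R\setminus\mathcal A}(A)$, and the last summand has dimension $\gamma$. Hence
$$\dim H(W)\le K(W)\le\gamma+\sum_{\lambda\in\mathcal A}\min\{\mu(\{\lambda\})/\theta,\ \rho(W)\}.\tag{1}$$
By dominated convergence,
$$\rho(W_k)\to0\quad\Longrightarrow\quad K(W_k)\to\gamma.\tag{2}$$

Let $R\ge1$ be an integer, and suppose the points of $W\subset I$ are at mutual $G$-distance greater than $2R$. For $x\in W$, the vectors $A^ke_x$ with $0\le k<R$ are linearly independent, because the cluster of $x$ is infinite. Vectors belonging to different $x$ have disjoint supports. By mass transport and (1),
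$$K(W)\ge R\rho(W).\tag{3}$$

## 3. Combs and marks

A *comb of level $\ell\ge1$* consists of a geodesic $x_0,\dots,x_{20\ell}$ in $G$ and vertices $w_1,\dots,w_{2\ell}$ off this path, with $w_i$ adjacent to $x_{10i}$. Since degrees are at least three, every geodesic of length $20\ell$ extends to a comb. The $w_i$ are automatically distinct and pairwise nonadjacent.

The *root* of the comb is $x_0$. Its *body* is $D=\{x_1,\dots,x_{20\ell},w_1,\dots,w_{2\ell}\}$. Its *region* is $D$ together with all neighbours of $D$. *Tooth $i$* is the edge $x_{10i}w_i$ in bond percolation, and the site $w_i$ in site percolation.

The comb is *active* if:

- the path $x_0,\dots,x_{20\ell}$ is open;
- for each $k\le\ell$, exactly one of the teeth $2k-1,2k$ is open;
- all other edges meeting $D$ (bond case), or all other sites of the region (site case), are closed.

The choice of teeth is then a string $\sigma\in\{0,1\}^\ell$ of *bits*. The only open edge leaving $D$ is $x_1x_0$.

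We next select disjoint combs. A level-$\ell$ region has at most $\kappa\ell$ vertices, where $\kappa=22(\Delta+1)$. Each vertex lies in the regions of at most $\Delta^{45\ell}$ combs of level $\ell$. Fix $\zeta=\zeta(\Delta)>0$ so small that
$$\kappa\ell\sum_{i\ge\ell}(\zeta e^\kappa\Delta^{45})^i\le\tfrac14\qquad\text{for all }\ell\ge1.\tag{4}$$
*Propose* each comb of level $\ell$ with probability $\zeta^\ell$, independently of everything else. *Retain* a proposed comb if its region meets the region of no other proposed comb of equal or higher level. Retained combs have disjoint regions.

Let $\mathcal M_\ell$ be the set of roots in $I$ of retained active combs of level $\ell$. We call these vertices *marks*. The sets $\mathcal M_\ell$ are disjoint, and no mark lies in the body of a retained comb.

The *background* consists of all the randomness except the bits at the marks. Given the background, these bits are independent and uniform. Changing them affects neither the sets $\mathcal M_\ell$ nor the distances between marks.

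A set of marks, or a map between such sets, is *admissible* if it is determined by the background. If $Y$ is admissible, then so is the restriction of $\pi_Y$ to the marks.

Let $A_\sigma$ be the open adjacency matrix on the body when the bits are $\sigma$.

**Lemma 4.** *Let $x\in\mathcal M_\ell$ and $1\le L\le2^\ell$. Fix everything except the first $b=\lceil\log_2L\rceil$ bits at $x$. There is a set $\Lambda_x$ of at most $88\ell L^2$ real numbers, not depending on these $b$ bits, such that for $\lambda\notin\Lambda_x$:*

1. *$\lambda$ is not an eigenvalue of any of the $2^b$ possible matrices $A_\sigma$;*
2. *for at most one of the $2^b$ choices does $A$ have an $\ell^2$ eigenfunction with eigenvalue $\lambda$ that is nonzero at $x$.*

*Proof.* Put $g_\sigma(z)=\langle e_{x_1},(z-A_\sigma)^{-1}e_{x_1}\rangle$. We first show that these rational functions are distinct. Let $i$ be the first tooth at which $\sigma$ and $\sigma'$ differ, and say it is open in $\sigma$. Let $h\le10i$ be the open distance from $x_1$ to $w_i$ under $\sigma$. Every later $w_{i'}$ is at $G$-distance at least $10i+8$ from $x_1$. So the closed walks of length $2h$ from $x_1$ under $\sigma'$ form a proper subset of those under $\sigma$. Thus $g_\sigma\ne g_{\sigma'}$.

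Let $\Lambda_x$ consist of the eigenvalues of the $2^b$ matrices and the real zeros of the differences $g_\sigma-g_{\sigma'}$. Since $|D|=22\ell$,
$$|\Lambda_x|\le22\ell\,2^b+44\ell\binom{2^b}{2}=22\ell\,4^b\le88\ell L^2 .$$

Let $\lambda\notin\Lambda_x$. The equation $(\lambda-A)f=0$ on $D$ is equivalent to
$$f|_D=f(x)(\lambda-A_\sigma)^{-1}e_{x_1}.\tag{5}$$
Let $A^\circ$ be the open adjacency operator on $V\setminus D$. By (5), the restriction of a $\lambda$-eigenfunction $f$ to $V\setminus D$ satisfies
$$(\lambda-A^\circ)f=g_\sigma(\lambda)f(x)e_x .$$
Suppose $f,f'$ are real $\lambda$-eigenfunctions for $\sigma\ne\sigma'$. Symmetry of $A^\circ$ gives $(g_\sigma(\lambda)-g_{\sigma'}(\lambda))f(x)f'(x)=0$. Hence $f(x)f'(x)=0$. ∎

## 4. The transfer inequality

The next proposition says that moving marks to their nearest points in another set of marks, or back, loses little spectrum. The distance moved does not enter the bound.

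**Proposition 5.** *Let $S\subset\mathcal M_\ell$ and $Y\subset\mathcal M_j$ be admissible, with $j\ne\ell$. Suppose $\pi=\pi_Y$ is defined on $S$.*

*(a) If $\pi$ is at most $m$-to-one on $S$, and $1\le m\le L\le2^\ell$, then*
$$K(\pi S)\ge(1-m/L)K(S)-88\ell L^2\rho(S).$$

*(b) If $\pi$ is injective on $S$, and $1\le L\le2^j$, then*
$$K(S)\ge(1-1/L)K(\pi S)-88jL^2\rho(S).$$

*Proof.* Suppose first that $\pi$ is injective on $S$. Let $(X,Z)$ be either $(S,\pi S)$ or $(\pi S,S)$. Let $i$ be the level of the marks in $X$, and let $1\le L\le2^i$. We claim that
$$K(X\cup Z)-K(Z)\le\frac{K(X\cup Z)}L+88iL^2\rho(S).\tag{6}$$

Part (b) follows from (6) and monotonicity. For (a), use the labels to split $S$ into at most $m$ admissible sets $S_k$ on which $\pi$ is injective. Submodularity and (6) give
$$K(S\cup\pi S)-K(\pi S)\le\sum_k\big[K(S_k\cup\pi S_k)-K(\pi S_k)\big]\le\frac mLK(S\cup\pi S)+88\ell L^2\rho(S),$$
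and (a) follows.

To prove (6), we may assume that $d(x,\pi x)\le r$ on $S$ for a fixed $r$, by continuity of $K$ along increasing unions. For $\lambda\in\mathcal A$, define
$$U_\lambda=\{f\in\ell^2(V):\ f|_Z=0,\ (\lambda-A)f\in\ell^2(X)\}.$$

**Step 1: the spaces $U_\lambda$ are almost surely linearly independent.**

Suppose a finite sum $\sum f_\lambda$ vanishes, with $f_\lambda\in U_\lambda$. Put
$$u(z)=\sum_\lambda\frac{f_\lambda}{z-\lambda},\qquad h(z)=(z-A)u(z)=\sum_\lambda\frac{(\lambda-A)f_\lambda}{z-\lambda}.$$
Then $h(z)$ is supported on $X$, while $u(z)=(z-A)^{-1}h(z)$ vanishes on $Z$. It suffices to show that $h=0$, since then $u=0$ and all its residues $f_\lambda$ vanish.

Suppose $h\ne0$. For $x\in X$, let $\nu(x)\in\mathbb N\cup\{\infty\}$ be the order of vanishing at infinity of the coordinate $h_x(z)$. The $(y,x)$ entry of $(z-A)^{-1}=\sum_kA^kz^{-k-1}$ has order exactly $d(x,y)+1$. Expand the identity $u_y=0$ in powers of $1/z$, noting that each coefficient is a finite sum. The leading coefficient shows:

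$(*)$ For each $y\in Z$, the minimum of $\nu(x)+d(x,y)$ over $x\in X$, if finite, is attained at least twice.

*Case $X=S$.* Let $x$ minimize $\nu(x)+d(x,\pi x)$, and put $y=\pi x$. For every $x'\in X$,
$$\nu(x')+d(x',y)\ge\nu(x')+d(x',\pi x')\ge\nu(x)+d(x,y).$$
By $(*)$, equality holds throughout for some $x'\ne x$. Then $x'$ is another minimizer. Both $y$ and $\pi x'\ne y$ are nearest points of $Y$ to $x'$. Hence $\xi(\pi x')<\xi(\pi x)$ and $d(\pi x',\pi x)\le2r$.

*Case $X=\pi S$.* Let $x=\pi y$, with $y\in S$, minimize $\nu$. Since $x$ also minimizes $d(\cdot,y)$, statement $(*)$ gives $x'\ne x$ with $\nu(x')=\nu(x)$ and $d(x',y)=d(x,y)$. Then $x'$ is another minimizer, $\xi(x')>\xi(x)$, and $d(x,x')\le2r$.

In either case, iteration gives an infinite sequence of vertices with strictly monotone labels and steps of length at most $2r$. The expected number of such sequences with $n$ steps from a given vertex is at most $2\Delta^{(2r+1)n}/(n+1)!$, which tends to $0$. So almost surely no infinite sequence exists. This proves Step 1.

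**Step 2: a bound on the total dimension.**

Let $Q_\lambda=\overline{\mathbf 1_XU_\lambda}$ and $H=H(X\cup Z)$. The projection onto $H$ commutes with $A$ and fixes $\ell^2(X\cup Z)$. It therefore maps $U_\lambda$ into $U_\lambda\cap H$ without changing values on $X$. By (D2), Step 1 and (1),
$$\sum_\lambda\dim Q_\lambda\le\sum_\lambda\dim(U_\lambda\cap H)\le\dim H\le K(X\cup Z).\tag{7}$$

**Step 3: averaging over the bits.**

Let $N_\lambda=H_\lambda(X\cup Z)\ominus H_\lambda(Z)$. Its elements are $\lambda$-eigenfunctions vanishing on $Z$. An element that also vanishes on $X$ is orthogonal to $H_\lambda(X\cup Z)$, and so is zero. Thus $E_\lambda=\overline{\mathbf 1_XN_\lambda}$ satisfies
$$E_\lambda\subset Q_\lambda,\qquad\sum_\lambda\dim E_\lambda=K(X\cup Z)-K(Z).$$

On the event $o\in X$, condition on everything except the first $\lceil\log_2L\rceil$ bits at $o$. This fixes $X$ and $Z$, by admissibility. Let $\lambda\notin\Lambda_o$.

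The space $Q_\lambda$ does not depend on these bits. Indeed, the body $D$ at $o$ is disjoint from $X\cup Z$. By (5), the equations on $D$ only determine $f|_D$ from $f(o)$. No equation is imposed at $o$, and the remaining conditions do not involve $D$.

By Lemma 4, with conditional probability at least $1-1/L$, every $\lambda$-eigenfunction vanishes at $o$. In that case $P_{E_\lambda}e_o=0$. In all cases $\langle e_o,P_{E_\lambda}e_o\rangle\le\langle e_o,P_{Q_\lambda}e_o\rangle\le1$, and both inner products vanish if $o\notin X$. Therefore
$$\dim E_\lambda\le\frac{\dim Q_\lambda}L+\theta^{-1}\mathbb P(o\in X,\ \lambda\in\Lambda_o).$$
Sum over $\lambda$. Using (7), $|\Lambda_o|\le88iL^2$ and $\rho(X)=\rho(S)$, we obtain (6). ∎

## 5. The geometry of the marks

To apply Proposition 5 we need nearest-point maps with small fibres. Below, $B(v,\infty)$ means the cluster of $v$.

**Lemma 6.** *For all integers $\ell,m\ge1$,*
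$$\rho\{v\in I:\ |B(v,d(v,\mathcal M_\ell))|>(\Delta+1)m\}\le m\,e^{C\ell}\exp(-me^{-C\ell}).$$

*Proof.* Put $n=20\ell+1$ and $\chi=\Delta^{2n+1}$. We may assume $m\ge2\chi$, since otherwise the bound is trivial for large $C$. Put $k=\lceil m/\chi\rceil-1\ge m/(2\chi)$. Given $(G,o)$, colour $V$ with $\chi$ colours so that the balls $B_G(c,n)$ with centres of one colour are disjoint.

*Finding active combs.* Fix a colour. Call the balls of that colour not containing $o$ *boxes*. Explore the cluster of $o$ in a breadth-first order that does not depend on the colour. Stop when $m$ vertices have been discovered or the cluster is exhausted. When the exploration first discovers a vertex $u$ of a box $B_G(c,n)$, reveal all percolation variables inside that box.

At that moment $u$ is at $G$-distance $n$ from $c$. Choose a geodesic $u,x_0,\dots,x_{20\ell}=c$, and extend $x_0,\dots,x_{20\ell}$ to a comb. Its region lies in $B_G(c,n-1)$. Call the box a *success* if this comb is active and the edge $ux_0$ is open. This event involves at most $C\ell$ further variables, none of which was previously revealed. Its conditional probability is therefore at least $\alpha=e^{-C\ell}$.

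Let $\mathcal E$ be the event that at least $k$ boxes are entered and fewer than $\alpha k/2$ of the first $k$ are successes. Chernoff's bound gives $\mathbb P(\mathcal E)\le e^{-\alpha k/8}$. We claim that
$$\mathbb P(\mathcal E,\ o\in I)\le\theta\,me^{C\ell}e^{-\alpha k/8}.\tag{8}$$
This is immediate if $C$ may depend on $\theta$. In the transitive case, note that $\mathcal E$ is determined by the revealed variables, of which there are at most $me^{C\ell}$. If $o\in I$, then some vertex within distance one of these variables starts an infinite open path that uses only unrevealed variables. For each such vertex this has conditional probability at most $\theta$. A union bound gives (8).

Now suppose that $o\in I$ and that $\mathcal E$ fails for every colour. Let $r$ be the least radius with $|B(o,r)|\ge m$, so that $|B(o,r)|\le(\Delta+1)m$. Among the $m$ discovered vertices, at least $k+1$ share a colour, and at least $k$ of these are centres of boxes. Those boxes were entered at open distance at most $r-1$ from $o$. Hence so were the first $k$ boxes entered of that colour. We obtain a list of $q\ge\alpha k/2$ active combs with disjoint regions and roots in $B(o,r)$.

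*Retaining one of them.* Condition on the graph and the percolation. Say that a listed comb is *blocked* if its region meets that of a proposed unlisted comb of level at least $\ell$. A comb of level $i$ blocks at most $\kappa i$ listed combs. By independence of the proposals and (4), the number $J$ of blocked combs satisfies
$$\mathbb Ee^J\le\exp\Big(q\kappa\ell\sum_{i\ge\ell}\Delta^{45i}\zeta^ie^{\kappa i}\Big)\le e^{q/4}.$$
So $J<q/2$ except with probability at most $e^{-q/4}$. Each unblocked listed comb is retained independently with probability $\zeta^\ell$. Thus $B(o,r)$ meets $\mathcal M_\ell$ except with conditional probability at most $e^{-q/4}+e^{-\zeta^\ell q/2}$. Combining this with (8), summed over the colours, proves the lemma. ∎

**Lemma 7.** *For $\ell\ge1$ and $s\ge2$ there is a set $\mathrm{Bad}(\ell,s)\subset I$ of density at most $2^{-s}$ with the following property. Each $a\in\mathcal M_\ell$ is a nearest point of $\mathcal M_\ell$, ties allowed, for at most*
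$$N(\ell,s)=\exp\big(C(\ell+\log s)^2\big)$$
*vertices of $I\setminus\mathrm{Bad}(\ell,s)$. Moreover, every infinite cluster meets $\mathcal M_\ell$, and $\rho(\mathcal M_\ell)\ge e^{-C\ell^2}$.*

*Proof.* By Lemma 6 there is an integer $m\le se^{C\ell}$ such that
$$\mathrm{Bad}(\ell,s)=\{v\in I:|B(v,d(v,\mathcal M_\ell))|>m\}$$
has density at most $2^{-s}$. Fix $a\in\mathcal M_\ell$, and put
$$F_r=\{v:\ d(v,a)\le r,\ |B(v,d(v,a))|\le m\}.$$

Given $v\in F_{2r}$, take the vertex $u$ at distance $\min\{r,d(v,a)\}$ from $a$ on an open geodesic from $a$ to $v$. Then $B(u,d(u,a))\subset B(v,d(v,a))$, so $u\in F_r$. Also $v\in B(u,d(u,a))$. Hence $|F_{2r}|\le m|F_r|$.

We have $|F_1|\le\Delta+1$, and every vertex of $\bigcup_rF_r$ is within distance $m$ of $a$. Therefore
$$\Big|\bigcup_rF_r\Big|\le(\Delta+1)m^{\lceil\log_2m\rceil}\le N(\ell,s).$$
This proves the first claim. An infinite cluster missing $\mathcal M_\ell$ lies in $\mathrm{Bad}(\ell,s)$ for every $s$, so almost surely there is none. Finally, mass transport with $s=2$ gives $\frac34\le N(\ell,2)\rho(\mathcal M_\ell)$. ∎

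The sets $\mathrm{Bad}(\ell,s)$ will be used only in estimates, so they need not be admissible. From now on $\ell$ is large, and
$$t=\ell^8,\qquad j=\lceil10\log_2\ell\rceil,\qquad M=2^{\ell/2}.$$

**Lemma 8.** *Let $X\subset\mathcal M_\ell$ be admissible, with $\rho(X)\ge2^{-t}$. There is an admissible $Y\subset\mathcal M_j$ such that:*

1. *$\rho(Y)\le\rho(X)/4$, and $\pi_Y$ is defined on $X$;*
2. *the points lying in fibres of $\pi_Y|_X$ of size greater than $M$ have density at most $2^{-t^2}$.*

*Proof.* For $w\in\mathcal M_j$, put $T_Y(w)=\{x\in X:d(x,w)<d(x,Y)\}$. These sets shrink as $Y$ grows, and $T_Y(w)$ is empty if $w\in Y$.

Let $\beta=\rho(X)/(16t)$. Start with $Y=\varnothing$. In each round, let $W=\{w\in\mathcal M_j:|T_Y(w)|>32t\}$.

- If $\rho(W)\le\beta$, add all of $W$ to $Y$ and stop.
- Otherwise, add each point of $W$ to $Y$ independently with probability $q=\beta/\rho(W)$.

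Consider a round of the second kind, and let $Y'$ be the new set. Given $x\in X$, list the points of $W$ in its cluster by distance from $x$. Those with $d(x,w)<d(x,Y')$ precede the first sampled point, so their expected number is at most $1/q$. By mass transport,
$$\theta^{-1}\mathbb E\big[|T_{Y'}(o)|;\ o\in W\big]\le\rho(X)/q=16t\rho(W).$$
By Markov's inequality, $\rho(W)$ at least halves. So there are at most $\log_2(1/\beta)+2\le4t$ rounds, each adding density at most $\beta$. The final set $Y$ is admissible and satisfies
$$\rho(Y)\le\rho(X)/4,\qquad|T_Y(w)|\le32t\quad\text{for all }w\in\mathcal M_j.$$
A cluster meeting $X$ contains infinitely many points of $X$ and some $w\in\mathcal M_j$. Since $T_Y(w)$ is finite, the cluster meets $Y$. This proves part 1.

For $v\in I$, define
$$J(v)=(\{v\}\cap X)\cup\bigcup_{v':\,d(v,v')=1}T_Y(\pi_{\mathcal M_j}v').$$
Then $|J(v)|\le T:=1+32\Delta t$.

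Let $x\in X$ and $a=\pi_Yx$. On an open geodesic from $a$ to $x$, let $v$ be the last vertex for which $a$ is a nearest point of $\mathcal M_j$. We claim that $x\in J(v)$. This is clear if $v=x$. Otherwise, let $v'$ be the next vertex and put $w=\pi_{\mathcal M_j}v'$. Then $d(v',w)<d(v',a)$, so $d(x,w)<d(x,a)=d(x,Y)$. Thus $x\in T_Y(w)\subset J(v)$.

Call $x$ *spoiled* if $x\in J(v)$ for some $v\in\mathrm{Bad}(j,t^3)$. The spoiled points have density at most $T2^{-t^3}$. By the claim and Lemma 7, each fibre of $\pi_Y|_X$ contains at most
$$T\,N(j,t^3)=\exp(O(\log^2\ell))\le M/2$$
unspoiled points. So in a fibre of size greater than $M$, at least half the points are spoiled. The points of such fibres therefore have density at most $2T2^{-t^3}\le2^{-t^2}$. ∎

We will use these sets $Y$ as follows. Let $S,S'\subset\mathcal M_\ell$ be admissible sets on which $\pi_Y$ is defined, with $\pi_YS=\pi_YS'$. Suppose $\pi_Y$ is at most $m$-to-one on $S$ and injective on $S'$. Apply Proposition 5(a) to $S$, and then Proposition 5(b) to $S'$. For $m\le L\le2^\ell$ and $1\le L'\le\ell^{10}$, this gives
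$$K(S')\ge\Big(1-\frac mL-\frac1{L'}\Big)K(S)-88\ell(L^2+L'^2)\rho(S).\tag{9}$$

## 6. Proof of Theorem 1

The first lemma passes from level $\ell$ to a very sparse set at level $\ell^2$.

**Lemma 9.** *For large $\ell$ there is an admissible partial map $\Phi_\ell$ from $\mathcal M_\ell$ to $\mathcal M_{\ell^2}$ such that:*

1. *it is undefined on a set of density at most $2^{-\ell^8/2}$;*
2. *its image has density at most $2^{-\ell^8}$, and its fibres have size at most $2^{\ell^9}$;*
3. *for every admissible subset $S$ of its domain,*
$$K(\Phi_\ell S)\ge(1-1/\ell)K(S)-8^\ell\rho(S).$$

*Proof.* **Merging.** Put $X_0=\mathcal M_\ell$. As long as $\rho(X_i)>2^{-t}$, apply Lemma 8 to $X_i$ to obtain $Y_i$. Let $\psi_i$ send each fibre of $\pi_{Y_i}|_{X_i}$ of size at most $M$ to its point of smallest label, and leave $\psi_i$ undefined on the other fibres. Let $X_{i+1}$ be the image of $\psi_i$.

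Since $\rho(X_{i+1})\le\rho(X_i)/4$, the procedure stops after $n\le t$ steps, with $\rho(X_n)\le2^{-t}$. Put $\Psi_i=\psi_{i-1}\circ\dots\circ\psi_0$. The map $\Psi_n$ is undefined on a set of density at most $tM^t2^{-t^2}\le2^{-t}$. Call its fibres *classes*. They have size at most $M^t\le2^{\ell^9}$.

**Raising the level.** Call the fibres of $\pi_{\mathcal M_{\ell^2}}|_{\mathcal M_\ell}$ *cells*, and put $N=N(\ell^2,t)=\exp(O(\ell^4))$. Call a point *eligible* if its cell has at most $2N$ points. In any larger cell, at least half the points belong to $\mathrm{Bad}(\ell^2,t)$. So the ineligible points have density at most $2\cdot2^{-t}$.

Each nonempty cell of size at most $2N$ *elects* one of its points, uniformly and independently. A class with $k$ eligible points contains no elected point with probability at most $e^{-k/(2N)}$. We have $ke^{-k/(2N)}\le2N$ for all $k$. By mass transport, the eligible points in classes with no elected point have density at most $2N\rho(X_n)\le2N2^{-t}$.

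If a class contains elected points, call the one with the smallest label its *leader*. Let $\Phi_\ell$ send the whole class to $\pi_{\mathcal M_{\ell^2}}(\text{leader})$. Then $\Phi_\ell$ is undefined on a set of density at most $(3+2N)2^{-t}\le2^{-t/2}$, which is part 1. Distinct leaders lie in distinct cells, so the fibres of $\Phi_\ell$ are classes. This gives part 2.

**The loss in $K$.** Let $S^*$ be the set of leaders of the classes meeting $S$. Consider the sequence
$$S,\ \Psi_1S,\ \dots,\ \Psi_nS=\Psi_nS^*,\ \Psi_{n-1}S^*,\ \dots,\ \Psi_1S^*,\ S^*,\ \Phi_\ell S.$$
All these sets are admissible and have density at most $\rho(S)$.

The map $\pi_{Y_i}$ is at most $M$-to-one on $\Psi_iS$ and injective on $X_{i+1}$. It is also injective on $\Psi_iS^*$, because distinct leaders belong to distinct classes. So (9) applies to each of the first $2n$ steps, with $m=M$, $L=2^\ell$ and $L'=\ell^{10}$. Proposition 5(a) applies to the last step, with $m=1$ and $L=2^\ell$. Part 3 follows because, for large $\ell$,
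$$(2t+1)(2^{-\ell/2}+\ell^{-10})\le1/\ell,\qquad(2t+1)\,88\ell\,(4^\ell+\ell^{20})\le8^\ell.\qquad∎$$

To start the iteration, we need a set on which the additive error $8^\ell\rho(S)$ is small compared with $K(S)$.

**Lemma 10.** *For large $\ell$, every admissible $X\subset\mathcal M_\ell$ with $\rho(X)\ge2^{-\ell^3}$ contains an admissible set $S$ with*
$$\rho(S)\ge2^{-\ell^7},\qquad K(S)\ge16^\ell\rho(S).$$

*Proof.* Put $R=\ell^6$ and $n=4\ell$. Give the vertices fresh labels. Let $X_0$ consist of the points $x\in X$ whose fresh label is the smallest in $B_G(x,2R)$. These points are at mutual $G$-distance greater than $2R$, and $\rho(X_0)\ge\Delta^{-2R-1}\rho(X)$.

Given $X_i$ with $\rho(X_i)\ge2^{-\ell^7}$, apply Lemma 8 to obtain $Y_i$. The points in singleton fibres of $\pi_{Y_i}|_{X_i}$ have density at most $\rho(X_i)/4$. So do the points in fibres larger than $M$. From each remaining fibre choose a pair of points using the labels, and put one point of each pair into $X_{i+1}$. Then $\rho(X_{i+1})\ge\rho(X_i)/(2M)$. Since
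$$2^{-\ell^3}\Delta^{-2\ell^6-1}(2M)^{-4\ell}\ge2^{-\ell^7},$$
we can continue up to $X_n$, and $\rho(X_n)\ge2^{-\ell^7}$.

Put $S_n=X_n$. Going backwards, let $S_i\subset X_i$ be the union of the pairs chosen at step $i$ that meet $S_{i+1}$. Then $\rho(S_i)=2\rho(S_{i+1})$. Inequality (9), with $m=2$ and $L=L'=\ell^2$, gives
$$K(S_{i+1})\ge(1-3\ell^{-2})K(S_i)-176\ell^5\rho(S_i).$$
By (3), $K(S_0)\ge\ell^6\rho(S_0)$. Therefore
$$K(S_n)\ge\big((1-12/\ell)\ell^6-352\ell^5\big)\rho(S_0)\ge\rho(S_0)=16^\ell\rho(S_n).$$
Take $S=S_n$. ∎

**Proof of Theorem 1.** Fix a large $\ell_0$, and put $\ell_{k+1}=\ell_k^2$. Let $X\subset\mathcal M_{\ell_0}$ be the admissible set on which all the compositions $\Phi_{\ell_k}\circ\dots\circ\Phi_{\ell_0}$ are defined. By parts 1 and 2 of Lemma 9,
$$\rho(\mathcal M_{\ell_0}\setminus X)\le\sum_{k\ge0}2^{-\ell_k^8/2}\prod_{i<k}2^{\ell_i^9}\le\sum_{k\ge0}2^{-\ell_k^8/2+2\ell_k^{9/2}}\le2^{-\ell_0^7}.$$
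Lemma 7 gives $\rho(\mathcal M_{\ell_0})\ge e^{-C\ell_0^2}$. Hence $\rho(X)\ge2^{-\ell_0^3}$.

Let $W_0\subset X$ be the set given by Lemma 10, and put $W_{k+1}=\Phi_{\ell_k}W_k$. Then $\rho(W_{k+1})\le2^{-\ell_k^8}$, which tends to $0$. For large $\ell_0$,
$$\prod_{k\ge0}(1-1/\ell_k)\ge\tfrac12,\qquad\sum_{k\ge1}8^{\ell_k}\rho(W_k)\le\sum_{k\ge0}2^{3\ell_k^2-\ell_k^8}\le2^{-\ell_0^7}\le\rho(W_0).$$
Iterating part 3 of Lemma 9, we obtain for every $k$
$$K(W_k)\ge\big(\tfrac12\,16^{\ell_0}-8^{\ell_0}-1\big)\rho(W_0)\ge2^{-\ell_0^7}.$$
By (2), $K(W_k)\to\gamma$. Therefore
$$\operatorname{cont}(\mu)\ge2^{-\ell_0^7}\,\theta.$$
When $G$ is a fixed transitive graph, $\ell_0$ depends only on $\Delta$ and $\varepsilon$. Together with the bound $\operatorname{cont}(\mu)\le\theta$, this proves the theorem. ∎

## 7. Proofs of the corollaries

**Corollary 2.** By [LNW], the spectral measure of the switch–walk–switch operator at the identity equals the expected spectral measure of $A/\deg(G)$ for site percolation on $G$ with $p=1/|F|$. All group elements have the same spectral measure. So the operator has pure point spectrum exactly when $\mu$ is purely atomic. If $\deg(G)\ge3$, apply Theorem 1. If $\deg(G)\le2$, then $\theta=0$ and $\mu$ is purely atomic. ∎

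**Corollary 3.** We use the following form of Lück approximation ([ATV]; see [BSV, §1.5]). If finite graphs of uniformly bounded degree converge locally, then the normalized multiplicity of each $\lambda$ converges to the mass of $\{\lambda\}$ under the limiting expected spectral measure.

Let $\mu_n$ be the expected spectral measure of the conditioned cluster at $p_n$, and let $\mu_\infty$ be that of the limit. Since $0<p_c<1$, Theorem 1 gives $\operatorname{cont}(\mu_n)\ge c(d)$ for large $n$.

By the ergodic theorem, each conditioned cluster is a local limit of finite graphs, namely the intersections of $I$ with large boxes. A diagonal argument therefore gives $\mu_n(\{\lambda\})\to\mu_\infty(\{\lambda\})$ for every $\lambda$. By Fatou's lemma,
$$\sum_\lambda\mu_\infty(\{\lambda\})\le\liminf_n\sum_\lambda\mu_n(\{\lambda\})\le1-c(d).\qquad∎$$
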